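\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\rv}{{\rm rv}}
\newcommand{\Rot}{{\rm Rot}}
\newcommand{\len}{{\rm len}}
\newcommand{\var}{{\rm var}}
\newcommand{\spr}{{\rm spr}}
\newcommand{\supp}{{\rm supp}\,}

\title[Rational Vertices]{Rational Vertices of Stable Norms and Rotation Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

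\begin{abstract}
The unit ball of the stable norm of a closed Riemannian manifold is the rotation set of its geodesic flow. We study the face of this ball that is selected by a cohomology class. For every negatively curved metric, in any dimension, we show that each class outside a closed set of Hausdorff codimension at least one selects a vertex with rational direction. In particular, the stable norm is never differentiable when the first Betti number is at least two. For an arbitrary metric, the same bound holds among the classes that have a hyperbolic minimizing measure. We further obtain complete devil's staircases for Frenkel--Kontorova chains of any dimension with hyperbolic minimizing measures, for every H\"older potential on a transitive subshift of finite type, and for the joint spectral radius of every finite set of matrices. Finally, we construct a potential with stretched exponential variations whose staircase is a straight line.
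\end{abstract}
\keywords{Stable norm, rotation sets, ground states, mode locking, devil's staircase, joint spectral radius}
\subjclass[2020]{Primary 37J51, 37D35; Secondary 53C22, 37D25, 15A60}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $M$ be a closed Riemannian manifold. The stable norm on $H_1(M;\bR)$ measures the asymptotic length needed to represent large multiples of a homology class. Its unit ball $B$ is the limit shape of large balls in the universal free abelian cover of $M$. A basic problem of Aubry--Mather theory is to decide where $B$ is smooth and where it has corners.

For surfaces this problem is well understood. On the two-torus, Mather \cite{Ma} and Bangert \cite{Ba2} showed that corners occur only in rational directions, and characterized when they do. McShane and Rivin \cite{MR} treated hyperbolic punctured tori. Massart \cite{Mas} described $B$ near rational directions in higher genus, where it is neither smooth nor strictly convex. These works use that minimal geodesics on a surface cannot cross. In higher dimensions much less is known. Burago, Ivanov and Kleiner \cite{BIK} proved partial differentiability in irrational directions, and Babenko and Balacheff \cite{BB} realized rational polytopes by specially built metrics. To our knowledge it has been open whether the stable norm of a negatively curved manifold of dimension at least three can be differentiable, or even Euclidean.

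In statistical physics the same problem is known as the completeness of the devil's staircase. One asks whether the density of the ground state is rational and locally constant at almost every value of the chemical potential. Aubry \cite{Au} obtained completeness for one-dimensional Frenkel--Kontorova chains under a uniform lower bound on the Lyapunov exponents. Bak and Bruinsma \cite{BaBr} did so for lattice gases with convex pair interactions. Related staircases were found by Bousch \cite{Bo} for the doubling map, and by Morris and Sidorov \cite{MS} and Jenkinson and Pollicott \cite{JP} for special pairs of $2\times2$ matrices. In all of these models the ground states are ordered like the orbits of a circle rotation.

Without such an order, the known results concern typical potentials. Contreras \cite{C} proved that a generic Lipschitz potential over an expanding map has a periodic ground state. Prevalent versions are due to Gao, Shen and Zhang \cite{GSZ} for analytic expanding circle maps and to Hao, Koval and Li \cite{HKL} for subshifts of finite type. These theorems perturb the potential in infinitely many directions. They give no information about a prescribed potential or metric.

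We keep the system fixed and follow an idea of Kucherenko and Wolf \cite{KW}. They consider all linear combinations $\alpha\cdot\Phi$ of the coordinates of a vector-valued potential $\Phi$ at once, and locate the ground states on the face of the rotation set selected by the direction $\alpha$. For locally constant potentials on subshifts of finite type the rotation set is a polyhedron \cite{Z}, while continuous potentials realize every compact convex set \cite{KW1}. The problems above lie between these two cases, since one coordinate (length or energy) is real and the others (homology or particle number) are integers. We show that this structure, together with hyperbolicity, determines the type of the face in almost every direction.

\subsection{Statement of the Results}
Let $b$ be the first Betti number of $M$, and let $\|\cdot\|^*$ be the norm on $H^1(M;\bR)$ dual to the stable norm. A point of $\partial B$ is \emph{rational} if it is a positive multiple of an integral class. We call $c\in H^1(M;\bR)$ \emph{locked} if there is a rational $y\in\partial B$ such that $\|c'\|^*=c'\cdot y$ for all $c'$ near $c$. In this case all classes near $c$ select the face $\{y\}$, and we call $y$ a \emph{rational vertex}. Our main result is the following (see Theorem \ref{thm:anosov}).

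\begin{thmA}
Let $M$ be a closed Riemannian manifold with $b\ge2$ whose geodesic flow is Anosov, for instance a manifold of negative curvature.
\begin{enumerate}
\item[(a)] The classes that are not locked form a closed set of Hausdorff dimension at most $b-1$.
\item[(b)] The ball $B$ is the closed convex hull of its rational vertices. In particular, the stable norm is not differentiable on $H_1(M;\bR)\setminus\{0\}$.
\item[(c)] Suppose $\|c\|^*=1$, $y_0\in B$, and $1-c\cdot y\ge a|y-y_0|^p$ for some $a,p>0$ and all $y\in B$. Then $y_0$ is rational.
\end{enumerate}
\end{thmA}

Part (c) says that at an irrational point $B$ does not bend away from a supporting hyperplane at any polynomial rate. The bound in (a) is optimal, because the boundary of the normal cone of a vertex has dimension $b-1$.

Uniform hyperbolicity is not essential. We say that a convex function $P:\bR^m\to\bR$ is \emph{locked at $t$} if near $t$ it is affine with rational gradient. The staircase $\nabla P$ is \emph{complete} if $P$ is locked almost everywhere. The next result (see Theorems \ref{thm:metric} and \ref{thm:fk}) shows that, up to a set of codimension one, locking can fail only in the presence of zero Lyapunov exponents.

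\begin{thmB}
\begin{enumerate}
\item[(a)] On any closed Riemannian manifold with $b\ge2$, the classes that have a hyperbolic minimizing measure and are not locked form a set of Hausdorff dimension at most $b-1$.
\item[(b)] For any smooth Frenkel--Kontorova chain in $\bR^d$, the parameters that have a hyperbolic minimizing measure and are not locked form a set of Hausdorff dimension at most $d-1$.
\end{enumerate}
\end{thmB}

For lattice gases and matrix products we need neither convexity nor genericity assumptions (see Theorems \ref{thm:holder} and \ref{thm:jsr}).

\begin{thmC}
Each of the following functions of $t\in\bR^m$ is locked outside a closed set of Hausdorff dimension at most $m-1$:
\begin{enumerate}
\item[(a)] $\max_\mu\int(\varphi+t\cdot\Phi)\,d\mu$, where $\mu$ runs over the invariant probability measures of a transitive subshift of finite type, $\varphi$ is H\"older continuous, and $\Phi$ is locally constant with values in $\bZ^m$;
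\item[(b)] $\log\varrho(e^{t_1}A_1,\dots,e^{t_m}A_m)$, where $\varrho$ is the joint spectral radius and $A_1,\dots,A_m$ are complex $d\times d$ matrices with $\varrho(A_1,\dots,A_m)>0$.
\end{enumerate}
\end{thmC}

The H\"older assumption cannot be relaxed by much (see Theorem \ref{thm:example}).

\begin{thmD}
For each $\gamma\in(0,1)$ there are a full shift, a potential $\varphi$ with $n$-th variation $O(e^{-n^\gamma})$, and a $\{0,1\}$-valued function $\Phi$ of the first symbol such that $\max_\mu\int(\varphi+t\Phi)\,d\mu=t^2/2$ for all $t\in[0,1]$.
\end{thmD}

The proofs have two steps. First we approximate an optimal measure by closed chains of length $e^{o(n)}$ with error $e^{-n}$. For subshifts this phenomenon was discovered by Bressaud and Quas \cite{BQ}, and Morris \cite{Mo} transferred it to matrix products. We give an entropy version of the Bressaud--Quas counting argument, which applies to non-uniformly hyperbolic measures. Second, we use that each chain carries an integer vector. If two consecutive vectors are not parallel, then the direction lies exponentially close to one of subexponentially many affine subspaces of codimension two.

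Section 2 collects background material. The second step is carried out in Section 3 and the first in Section 4. Section 5 treats stable norms, and Section 6 treats chains, lattice gases and matrices. Section 7 contains the example of Theorem D.

\section{Preliminaries}
We write $|\cdot|$ for the Euclidean norm. All invariant measures are Borel probability measures. The letter $C$ denotes constants that do not depend on $n$.

\subsection{Rotation sets and ground states}
Let $X$ be a subshift with shift map $\sigma$, and let $\Psi:X\to\bR^k$ be continuous. The rotation set $\Rot(\Psi)$ consists of the vectors $\rv(\mu)=\int\Psi\,d\mu$ with $\mu$ invariant. For a unit vector $\alpha$, the face $F_\alpha$ is the subset of $\Rot(\Psi)$ on which $y\mapsto\alpha\cdot y$ is maximal. A ground state in the direction $\alpha$ is an accumulation point of equilibrium states of $\beta\alpha\cdot\Psi$ as $\beta\to\infty$. By \cite[Theorem A]{KW}, its rotation vector lies in $F_\alpha$.

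\subsection{The stable norm}
Let $M$ be closed and connected, with a $C^\infty$ Riemannian metric. We identify $H_1(M;\bZ)$ modulo torsion with $\bZ^b$, and both $H_1(M;\bR)$ and $H^1(M;\bR)$ with $\bR^b$. The unit ball of $\|\cdot\|^*$ is the symmetric convex body
\[
K=\{c:\ c\cdot[\gamma]\le\len(\gamma)\text{ for all closed curves }\gamma\},
\]
and the stable norm is $\|h\|=\max_{c\in K}c\cdot h$, see \cite{Ba1}. In particular $\|[\gamma]\|\le\len(\gamma)$.

Let $\mu$ be a measure on the unit tangent bundle $SM$ that is invariant under the geodesic flow. Its rotation vector is defined by $c\cdot\rv(\mu)=\int\omega(v)\,d\mu(v)$, where $\omega$ is a closed form representing $c$. We call $\mu$ \emph{minimizing} for $c$ if $c\cdot\rv(\mu)=\|c\|^*$. The next lemma is standard, and we include its short proof.

\begin{lemma}\label{lem:cal}
Let $c\in\partial K$ be represented by $\omega$. There is a Lipschitz function $u:M\to\bR$ such that every curve $\gamma$ from $x$ to $y$ satisfies
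\[
\cE(\gamma):=\len(\gamma)-\int_\gamma\omega+u(x)-u(y)\ge0 .
\]
The class $c$ has an ergodic minimizing measure. Moreover, $\cE$ vanishes on each geodesic segment whose initial vector lies in the support of a minimizing measure.
\end{lemma}
\begin{proof}
Fix $o\in M$, and let $u(x)$ be the infimum of $\len(\gamma)-\int_\gamma\omega$ over the curves from $o$ to $x$. This expression is non-negative on closed curves, so $u$ is finite. Concatenating curves gives $\cE\ge0$. Applying this to shortest geodesics shows that $u$ is Lipschitz.

The value of $\cE$ on the segment of length $T$ with initial vector $v$ is continuous in $v$, and its $\mu$-integral is $T(1-c\cdot\rv(\mu))$. Hence $c\cdot\rv(\mu)\le1$, and equality forces $\cE$ to vanish on the support. Since $c\in\partial K$, there are closed geodesics with $c\cdot[\gamma]/\len(\gamma)\to1$. An accumulation point of their invariant measures is minimizing, and so is almost every ergodic component of it.
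\end{proof}

Comparing support functions, we see that $B$ is the set of all rotation vectors. The face of $B$ selected by $c$ consists of the rotation vectors of the minimizing measures for $c$.

\subsection{Hyperbolic measures}\label{ss:hyp}
Consider either a $C^\infty$ diffeomorphism $f$ or a $C^\infty$ flow $\phi$ without fixed points, on a Riemannian manifold of dimension $D$. For a flow we put $f=\phi_1$. For a diffeomorphism we put $\phi_j=f^j$, $j\in\bZ$. An ergodic measure $\mu$ with compact support is \emph{hyperbolic} if all its Lyapunov exponents are non-zero, except the one along the flow. Every ergodic measure of an Anosov flow is hyperbolic.

Let $\lambda>0$ be the least modulus of a non-zero exponent. Let $E^u\oplus E^c\oplus E^s$ be the Oseledets splitting, where $E^c$ is the flow direction, or zero for a diffeomorphism. We use the Lyapunov norms of Pesin theory, see \cite[Sections S.2 and S.3]{KM}. For each $\kappa>0$ there are a measurable function $\ell\ge1$ and norms $|\cdot|_x$, defined on an invariant set of full measure, with the following properties.
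\begin{enumerate}
\item[(L1)] $\ell(f^{\pm1}x)\le e^\kappa\ell(x)$, and $|v|\le|v|_x\le\ell(x)|v|$, where $|v|$ is the Riemannian norm.
\item[(L2)] $|v|_x$ is the maximum of the norms of the three components of $v$.
\item[(L3)] In these norms $Df$ expands $E^u$ by at least $e^{\lambda-\kappa}$ and has norm at most $e^\kappa$ on $E^c\oplus E^s$. The same holds for $Df^{-1}$ with $E^u$ and $E^s$ exchanged.
\end{enumerate}

\subsection{Notions from convex geometry}
Let $K\subset\bR^b$, $b\ge2$, be any closed convex set with non-empty interior. For $c\in K$ and $h\in\bZ^b\setminus\{0\}$ we define the \emph{slack}
\[
\delta(c,h)=\sup_{c'\in K}c'\cdot h-c\cdot h\in[0,\infty].
\]
The set $\{c\in K:\delta(c,h)=0\}$ is a \emph{rational face} of $K$. It is a \emph{rational facet} if it has dimension $b-1$.

We call $c\in\partial K$ \emph{approximable} if there are $h_n\in\bZ^b\setminus\{0\}$ with
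\begin{equation}\label{eq:appr}
\log|h_n|=o(n)\quad\text{and}\quad\delta(c,h_n)\le e^{-n}\quad\text{for all large }n.
\end{equation}
It suffices to find $\chi>0$ with the following property: for every $\epsilon>0$ and all large $n$, some $h\ne0$ satisfies $|h|\le e^{\epsilon n}$ and $\delta(c,h)\le e^{-\chi n}$. Indeed, one then takes for $h_n$ a shortest vector with slack at most $e^{-n}$.

\section{Rational facets of convex sets}
This section involves no dynamics. It is important that \eqref{eq:appr} is required for all large $n$, and not only along a subsequence.

\begin{theorem}\label{thm:convex}
The approximable points of $\partial K$ that do not lie in the relative interior of a rational facet form a set of Hausdorff dimension at most $b-2$.
\end{theorem}
\begin{proof}
It suffices to consider the points with $|c|\le R$. Fix $\epsilon\in(0,1)$. Let $E_n$ be the set of such $c\in K$ for which there are linearly independent $h,h'\in\bZ^b$ with norms at most $e^{\epsilon n}$ and slacks at most $e^{-n}$.

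Fix such a pair, and consider the $2\times b$ matrix with rows $h$ and $h'$. The product of its singular values is $|h\wedge h'|\ge1$, and the larger one is at most $2e^{\epsilon n}$. Hence the smaller one is at least $e^{-\epsilon n}/2$. It follows that $c$ lies within
\[
r_n=4e^{-(1-\epsilon)n}
\]
of the $(b-2)$-dimensional affine subspace on which the affine functions $\delta(\cdot,h)$ and $\delta(\cdot,h')$ both vanish. There are at most $Ce^{2b\epsilon n}$ pairs. Thus $E_n$ is covered by $Ce^{2b\epsilon n}r_n^{-(b-2)}$ balls of radius $Cr_n$. The series $\sum_ne^{2b\epsilon n}r_n^{s}$ converges for $s>2b\epsilon/(1-\epsilon)$. Therefore the set $E$ of points that belong to infinitely many $E_n$ has dimension at most $b-2+2b\epsilon/(1-\epsilon)$.

Now let $c\notin E$ be approximable, with vectors $h_n$ as in \eqref{eq:appr}. For large $n$, both $h_n$ and $h_{n+1}$ have norm at most $e^{\epsilon n}$ and slack at most $e^{-n}$. So they are linearly dependent. Hence all $h_n$ with large $n$ are non-zero integer multiples of one primitive vector $h$. The slack is positively homogeneous in $h$, so
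\[
\min\{\delta(c,h),\delta(c,-h)\}\le e^{-n}\quad\text{for all large }n.
\]
We conclude that $c$ lies in a rational face.

There are countably many rational faces. Those that are not facets, and the relative boundaries of those that are, have dimension at most $b-2$. Letting $\epsilon\to0$ finishes the proof.
\end{proof}

We also need a version for a convex function $P:\bR^m\to\bR$. A \emph{minorant} of $P$ is a triple $(p,q,a)\in\bZ^m\times\bN\times\bR$ with $a+t\cdot p\le qP(t)$ for all $t$. Its \emph{slack at $t$} is $qP(t)-a-t\cdot p$.

\begin{corollary}\label{cor:function}
Let $S$ be the set of $t\in\bR^m$ for which there is $\chi>0$ with the following property. For every $\epsilon>0$ and all large $n$, some minorant with $q\le e^{\epsilon n}$ has slack at most $e^{-\chi n}$ at $t$. Then the points of $S$ at which $P$ is not locked form a set of Hausdorff dimension at most $m-1$.
\end{corollary}
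\begin{proof}
Let $K\subset\bR^{m+1}$ be the epigraph of $P$, and let $c=(t,P(t))$. If $(p,q,a)$ is a minorant and $h=(p,-q)$, then $\delta(c,h)$ is at most the slack of the minorant at $t$. If this slack is at most $1$, then
\[
e\cdot p\le q\,(P(t+e)-P(t))+1
\]
for every unit vector $e$, so that $|h|\le Cq$. Hence $c$ is approximable whenever $t\in S$.

The relative interior of a rational facet of $K$ projects onto an open set on which $P$ is affine with rational gradient. Projections do not increase Hausdorff dimension, so the claim follows from Theorem \ref{thm:convex}.
\end{proof}

\section{Short closed chains}
Bressaud and Quas \cite{BQ} bound the shortest period of a subshift of finite type by observing that, in the absence of short cycles, a path is determined by its set of vertices. We apply their observation to a Markov chain. Below, $H$ denotes Shannon entropy.

\begin{lemma}\label{lem:cycle}
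Let $g$ preserve a probability measure $\mu$, and let $\cQ$ be a countable partition with finite entropy. Put
\[
I=2H(\cQ)-H(\cQ\vee g^{-1}\cQ).
\]
Then there are $r\le2e^{I+1}$ atoms $Q_1,\dots,Q_r$ of $\cQ$ with $\mu(Q_i\cap g^{-1}Q_{i+1})>0$ for all $i$, where $Q_{r+1}=Q_1$.
\end{lemma}
\begin{proof}
Draw an edge from $Q$ to $Q'$ if $\mu(Q\cap g^{-1}Q')>0$. Suppose this graph has no closed walk of length at most $m$. Then a walk with $m$ vertices does not repeat a vertex. It is also determined by its set of vertices. Indeed, a different walk on the same set would contain an edge pointing backwards along the first one, and this would give a closed walk of length at most $m$.

Let $W_1,W_2,\dots$ be the stationary Markov chain for which $(W_1,W_2)=(Q,Q')$ with probability $\mu(Q\cap g^{-1}Q')$. Then
\[
H(W_1,\dots,W_m)=mH(\cQ)-(m-1)I.
\]
Let $V$ be obtained from $(W_1,\dots,W_m)$ by an independent, uniformly distributed permutation. By the first paragraph, $V$ determines both the walk and the permutation. Each coordinate of $V$ has entropy $H(\cQ)$. Hence
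\[
mH(\cQ)-(m-1)I+\log m!=H(V)\le mH(\cQ).
\]
Since $I\ge0$ and $m!\ge(m/e)^m$, we obtain $m\le e^{I+1}$. Thus there is a closed walk of length at most $e^{I+1}+1$.
\end{proof}

Next we apply the lemma to a hyperbolic measure. The return time partition in the proof is due to Ma\~n\'e \cite{Man}.

\begin{proposition}\label{prop:chain}
Let $\mu$ be a hyperbolic measure as in Section \ref{ss:hyp}, and let $\epsilon>0$. For all large $n$ there are $r\le e^{\epsilon n}$ points $x_1,\dots,x_r\in\supp\mu$ and times $T_i\in[2n,2n+2]$ such that
\[
d(\phi_{T_i}x_i,x_{i+1})\le e^{-\lambda n/2}\quad\text{for all }i,\text{ where }x_{r+1}=x_1.
\]
For a diffeomorphism one can take $T_i=2n+1$.
\end{proposition}
\begin{proof}
Choose $\kappa\in(0,1)$ so small that
\[
e^{\lambda-\kappa}-\kappa\ge e^{2\lambda/3}\ge e^\kappa+\kappa\quad\text{and}\quad4D(1+\lambda)\kappa<\epsilon .
\]
We work on an invariant full measure subset $Z$ of $\supp\mu$ on which (L1)--(L3) hold. For $0<\eta<1$ the set $Z$ can be cut into $C\eta^{-D}$ measurable pieces of diameter at most $\eta$.

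\smallskip
\emph{Step 1. Orbits that stay close.} Write $f^{\pm1}$ in exponential coordinates along the orbit of $x$. By (L1) there is $\rho\in(0,1)$ such that, on the Riemannian ball of radius $\rho/\ell(x)$, these maps differ from their derivatives at the origin by maps that are $\kappa$-Lipschitz in the Lyapunov norms. Suppose that
\begin{equation}\label{eq:close}
d(f^jy,f^jx)\le\rho/\ell(f^jx)\quad\text{for }|j|\le n,
\end{equation}
and that the same holds with $z$ in place of $y$. Put
\[
v_j=\exp_{f^jx}^{-1}(f^jy)-\exp_{f^jx}^{-1}(f^jz).
\]
Each $v_j$ has Lyapunov norm at most $2$.

Assume that $v_0$ has no component in $E^c$. Then its norm is attained by the $E^u$-component or by the $E^s$-component. In the first case, (L3) and the choice of $\kappa$ show by induction that the same is true for $v_1,\dots,v_n$, and that the norm grows at each step by a factor of at least $e^{2\lambda/3}$. In the second case we argue with $f^{-1}$. In both cases
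\begin{equation}\label{eq:thin}
d(y,z)\le Ce^{-2\lambda n/3}.
\end{equation}

\emph{Step 2. A partition.} Choose $\ell_0$ such that $\Lambda=\{\ell\le\ell_0\}$ has measure at least $1-\kappa$. Let $\tau$ be the first return time of $f$ to $\Lambda$. It is integrable on $\Lambda$ by Kac's lemma. Let $L\ge1$ be a Lipschitz constant of $f$ on $Z$.

One atom of our partition $\cP$ is $Z\setminus\Lambda$. The others are obtained by cutting each set $\Lambda\cap\{\tau=m\}$ into at most $C^m$ pieces of diameter at most $\rho\ell_0^{-1}(e^\kappa L)^{-m}$. Since $\tau$ is integrable, $H(\cP)<\infty$.

Put $\cP_n=\bigvee_{j=-n}^nf^{-j}\cP$. The set $G=\Lambda\cap f^n\Lambda$ is a union of atoms of $\cP_n$, and $\mu(G)\ge1-2\kappa$. We claim that two points $x,y\in G$ in the same atom of $\cP_n$ satisfy \eqref{eq:close}. Given $j\in[-n,n]$, let $i\in[-n,j]$ be the last time with $f^ix\in\Lambda$. Put $m=\tau(f^ix)$, so that $m>j-i$. Then
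\[
d(f^jy,f^jx)\le L^{j-i}\rho\ell_0^{-1}(e^\kappa L)^{-m}\le\rho\ell_0^{-1}e^{-\kappa(j-i)}\le\rho/\ell(f^jx).
\]

Refine $\cP_n$ to a partition $\cQ$ by cutting the atoms in $G$ into pieces of diameter at most $e^{-2\kappa n}$, and the remaining atoms into pieces of diameter at most $e^{-\lambda n}$. Then
\begin{equation}\label{eq:entropy}
H(\cQ)\le H(\cP_n)+2D\kappa n+2\kappa D\lambda n+C.
\end{equation}

\emph{Step 3. The atoms are thin.} We claim that, for large $n$, any two points $x,y$ in one atom of $\cQ$ satisfy
\begin{equation}\label{eq:flow}
d(y,\phi_sx)\le e^{-\lambda n/2}\quad\text{for some }|s|\le1,
\end{equation}
with $s=0$ for a diffeomorphism. Outside $G$ this holds with $s=0$. Let $x,y\in G$. For a diffeomorphism we apply Step 1 with $z=x$.

For a flow with vector field $\xi$ we have $\exp_x^{-1}(\phi_sx)=s\,\xi(x)+O(s^2)$. The projection onto $E^c$ at $x$ has norm at most $\ell_0$. By the intermediate value theorem there is $s$ with $|s|\le Ce^{-2\kappa n}$ such that $\exp_x^{-1}y$ and $\exp_x^{-1}(\phi_sx)$ have the same $E^c$-component. Put $z=\phi_sx$. For large $n$ and $|j|\le n$,
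\[
d(f^jz,f^jx)\le C|s|\le\rho\ell_0^{-1}e^{-\kappa n}\le\rho/\ell(f^jx).
\]
Thus Step 1 applies, and \eqref{eq:thin} gives \eqref{eq:flow}.

\smallskip
\emph{Step 4. The chain.} Let $g=f^{2n+1}$. The partition $\cP_n\vee g^{-1}\cP_n$ is the join of $4n+2$ consecutive iterates of $\cP$. The entropy of the join of $k$ consecutive iterates, divided by $k$, converges. Hence
\[
2H(\cP_n)-H(\cP_n\vee g^{-1}\cP_n)=o(n).
\]
Since $\cQ$ refines $\cP_n$, \eqref{eq:entropy} shows that the number $I$ in Lemma \ref{lem:cycle} is at most $4D(1+\lambda)\kappa n+o(n)$. For large $n$ the lemma gives a cycle of $r\le e^{\epsilon n}$ atoms. Choose $x_i\in Q_i\cap g^{-1}Q_{i+1}$, and apply \eqref{eq:flow} to $x=gx_i$ and $y=x_{i+1}$.
\end{proof}

\section{Stable norms}
We return to the dual ball $K$ of a closed Riemannian manifold with $b\ge2$. Here $\delta(c,h)=\|h\|-c\cdot h$. If $c$ lies in the relative interior of the rational facet defined by $h$, then $\|c'\|^*=c'\cdot h/\|h\|$ for all $c'$ near $c$. So all positive multiples of $c$ are locked.

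\begin{theorem}\label{thm:metric}
Every $c\in\partial K$ that has a hyperbolic minimizing measure is approximable. The classes that have a hyperbolic minimizing measure and are not locked form a set of Hausdorff dimension at most $b-1$.
\end{theorem}
\begin{proof}
Let $\mu$ be such a measure, and let $0<\epsilon<\lambda/4$. Apply Proposition \ref{prop:chain} to the geodesic flow. We build a closed curve $\gamma$ in $M$ as follows. For each $i$ we follow the geodesic with initial vector $x_i$ for time $T_i$. Then we move to the base point of $x_{i+1}$ along a curve of length at most $Ce^{-\lambda n/2}$. Put $h=[\gamma]\in\bZ^b$.

By Lemma \ref{lem:cal}, $\cE$ vanishes on the $r$ geodesic segments. It is at most $Ce^{-\lambda n/2}$ on each connecting curve. The values of $u$ cancel in the sum, and so for large $n$
\[
\delta(c,h)\le\len(\gamma)-c\cdot h\le Cre^{-\lambda n/2}\le e^{-\lambda n/4}.
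\]
Since $\len(\gamma)\ge2n$, this also shows that $h\ne0$. Further,
\[
|h|\le C\,\len(\gamma)\le Cnr\le e^{2\epsilon n}.
\]
As $\epsilon$ is arbitrarily small, $c$ is approximable.

By Theorem \ref{thm:convex}, the classes in $\partial K$ that have a hyperbolic minimizing measure and are not locked form a set of dimension at most $b-2$. The cone over this set has dimension at most $b-1$.
\end{proof}

\begin{theorem}\label{thm:anosov}
If the geodesic flow is Anosov, then statements {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem A hold.
\end{theorem}
\begin{proof}
Every non-zero class has an ergodic minimizing measure, and this measure is hyperbolic. Locking is an open condition. Hence (a) follows from Theorem \ref{thm:metric}.

Let $B'\subset B$ be the closed convex hull of the rational vertices. The support functions of $B'$ and $B$ agree at all locked classes, and these are dense by (a). Thus $B'=B$. At a rational vertex the ball $B$ has more than one supporting hyperplane. This proves (b).

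For (c), take $h_n$ as in \eqref{eq:appr} and put $y_n=h_n/\|h_n\|\in B$. Then
\[
a|y_n-y_0|^p\le1-c\cdot y_n\le Ce^{-n}.
\]
So the angle between $h_n$ and $h_{n+1}$ is exponentially small. If these vectors were linearly independent, the angle would be at least $(|h_n|\,|h_{n+1}|)^{-1}=e^{-o(n)}$. Hence $y_n$ is eventually constant, and its value is $y_0$.
\end{proof}

\begin{remark}
Suppose that the stable norm of some metric with $b\ge2$ is differentiable away from the origin. Then no class is locked. By Theorem \ref{thm:metric}, for almost every class all ergodic minimizing measures have a zero Lyapunov exponent transverse to the flow.
\end{remark}

\section{Complete staircases}
\subsection{Frenkel--Kontorova chains}
Let $V\in C^\infty(\bT^d)$, and put $E(x,v)=|v|^2/2+V(x)$ on $\bT^d\times\bR^d$. A \emph{configuration} of length $q$ is a sequence $(x_j,v_j)_{0\le j<q}$ with $x_{j+1}=x_j+v_j$. It is \emph{closed} if $x_q=x_0$ in $\bT^d$, and then $p=\sum_jv_j\in\bZ^d$. Mather's $\alpha$-function of the chain is the finite convex function
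\[
P(t)=\sup\frac1q\sum_{j=0}^{q-1}\big(t\cdot v_j-E(x_j,v_j)\big),
\]
where the supremum is taken over all closed configurations, see \cite{GT}. Thus each closed configuration gives a minorant $(p,q,-\sum_jE(x_j,v_j))$.

The equilibrium configurations are the orbits of the diffeomorphism
\[
f(x,v)=(x+v,\,v+\nabla V(x+v)).
\]
A compactly supported $f$-invariant measure is \emph{minimizing} for $t$ if it gives $t\cdot v-E$ the integral $P(t)$. If $P$ is locked at $t$, every such measure has the rational mean spacing $\int v\,d\mu=\nabla P(t)$.

\begin{theorem}\label{thm:fk}
The parameters $t\in\bR^d$ that have a hyperbolic minimizing measure and at which $P$ is not locked form a set of Hausdorff dimension at most $d-1$.
\end{theorem}
\begin{proof}
Let $u(x)$ be the infimum of $\sum_j(E(x_j,v_j)-t\cdot v_j+P(t))$ over the configurations from $0$ to $x$. Such sums are non-negative on closed configurations, and any two points can be joined in one step at bounded cost. Hence $u$ is bounded. It follows that the last step of an almost optimal configuration is bounded. Varying this step shows that $u$ is Lipschitz.

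The function
\[
\cE(x,v)=E(x,v)-t\cdot v+P(t)+u(x)-u(x+v)
\]
is non-negative and locally Lipschitz. It has integral zero for a minimizing measure $\mu$, and so it vanishes on $\supp\mu$.

Let $\mu$ be hyperbolic, and take the chain from Proposition \ref{prop:chain} with $\epsilon<\lambda/4$. Follow each of its $r$ orbit segments, and change the last step by at most $e^{-\lambda n/2}$ so that it ends at the base point of the next segment. We obtain a closed configuration of length $q=r(2n+1)\le e^{2\epsilon n}$. The slack at $t$ of its minorant is
\[
\sum_j\cE(x_j,v_j)\le Cre^{-\lambda n/2}\le e^{-\lambda n/4}
\]
for large $n$. Now apply Corollary \ref{cor:function}.
\end{proof}

\subsection{H\"older potentials}
Let $X$ be a transitive one-sided subshift of finite type. Let $\varphi:X\to\bR$ be H\"older continuous, and let $\Phi:X\to\bZ^m$ be locally constant. Put
\begin{equation}\label{eq:P}
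P(t)=\max_\mu\int(\varphi+t\cdot\Phi)\,d\mu.
\end{equation}
We use the Ma\~n\'e lemma \cite{Sa}: for each H\"older function $\psi$ on $X$ there is a H\"older function $u$ with $\psi+u-u\circ\sigma\le\max_\mu\int\psi\,d\mu$.

\begin{theorem}\label{thm:holder}
The function \eqref{eq:P} is locked outside a closed set of Hausdorff dimension at most $m-1$.
\end{theorem}
\begin{proof}
Fix $t$ and a measure $\mu$ that attains the maximum. Let $u$ be given by the Ma\~n\'e lemma for $\psi=\varphi+t\cdot\Phi$. The H\"older function $\cE=P(t)-\psi-u+u\circ\sigma$ is non-negative and vanishes on $\supp\mu$. Hence there is $\theta<1$ such that $\cE\le C\theta^n$ on each cylinder of length $n$ with positive measure.

Apply Lemma \ref{lem:cycle} to $g=\sigma^n$ and the partition into cylinders of length $n$. Here $I=o(n)$. We obtain $r=e^{o(n)}$ words $w_i$ of length $n$ such that each $w_iw_{i+1}$ has positive measure, with indices taken cyclically. In the periodic sequence $(w_1\cdots w_r)^\infty$ every word of length $n$ has positive measure. So for large $n$ this sequence belongs to $X$, and $\cE\le C\theta^n$ along its orbit.

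The sums of $\Phi$ and $\varphi$ over the period $q=rn$ define a minorant. Its slack at $t$ is the sum of $\cE$ over the period, which is at most $Cq\theta^n$. Thus every $t$ belongs to the set $S$ of Corollary \ref{cor:function}. The exceptional set is closed because locking is an open condition.
\end{proof}

In the setting of \cite{KW} this has the following consequence.

\begin{corollary}
Let $\Psi=(\varphi,\Phi)$. For all $\alpha\in S^m$ outside a closed set of Hausdorff dimension at most $m-1$, the face $F_\alpha$ of $\Rot(\Psi)$ is a single point. This point is locally independent of $\alpha$, and its last $m$ coordinates are rational. It is the rotation vector of every ground state in the direction $\alpha$.
\end{corollary}
\begin{proof}
Write $\alpha=(\alpha_0,\alpha')$. The equator $\alpha_0=0$ has dimension $m-1$. For $\alpha_0>0$ put $t=\alpha'/\alpha_0$. If $(y_0,y')\in F_\alpha$, then $y'$ is a subgradient of $P$ at $t$ and $y_0=P(t)-t\cdot y'$. So the assertion holds wherever $P$ is locked. For $\alpha_0<0$ we replace $\varphi$ by $-\varphi$.
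\end{proof}

\begin{remark}
A locked ground state need not be periodic. On the Thue--Morse subshift $Y\subset\{0,1\}^{\bN}$ the function $x_0-1/2$ is the coboundary of a locally constant function. Take $\Phi(x)=x_0$ and $\varphi=-{\rm dist}(\cdot,Y)$. For small $|t|$ the maximum in \eqref{eq:P} is then attained only by the Thue--Morse measure. Likewise, Theorem A does not assert that the minimizing measures of a locked class are carried by closed geodesics.
\end{remark}

\subsection{The joint spectral radius}
Let $A_1,\dots,A_m$ be complex $d\times d$ matrices. For a word $w$ of length $|w|$, let $A_w$ be the corresponding product and $\spr(A_w)$ its spectral radius. The joint spectral radius is $\varrho=\lim_n\max_{|w|=n}\|A_w\|^{1/n}$. Morris \cite{Mo} proved that for every finite set of matrices and every $N\in\bN$,
\begin{equation}\label{eq:morris}
0\le\varrho-\max_{|w|\le Q}\spr(A_w)^{1/|w|}=O(Q^{-N})\quad\text{as }Q\to\infty.
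\end{equation}

\begin{theorem}\label{thm:jsr}
If $\varrho(A_1,\dots,A_m)>0$, then $P(t)=\log\varrho(e^{t_1}A_1,\dots,e^{t_m}A_m)$ is locked outside a closed set of Hausdorff dimension at most $m-1$.
\end{theorem}
\begin{proof}
The function $P$ is finite, and it is convex as a limit of convex functions. Let $p(w)\in\bZ^m$ count the letters of $w$. Each word with $\spr(A_w)>0$ gives a minorant $(p(w),|w|,\log\spr(A_w))$.

Fix $t$ and $\epsilon>0$. Apply \eqref{eq:morris} to the matrices $e^{t_i}A_i$ with $Q=\lfloor e^{\epsilon n}\rfloor$ and $N>1+1/\epsilon$. For large $n$ we obtain a minorant with $q\le e^{\epsilon n}$ whose slack at $t$ is at most $CQ^{1-N}\le e^{-n}$. Corollary \ref{cor:function} gives the result.
\end{proof}

\begin{remark}
The vector of letter frequencies of a measure that maximizes the top Lyapunov exponent is a subgradient of $P$. By Fubini's theorem, for Lebesgue almost every tuple of real $d\times d$ matrices all such measures have the same rational letter frequencies. This is weaker than Maesumi's conjecture \cite{Mae} that almost every tuple has a periodic maximizing measure, which we do not prove.
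\end{remark}

\section{A potential without locking}
For a function $\psi$ on a one-sided shift, let $\var_n\psi$ be the supremum of $|\psi(x)-\psi(y)|$ over the pairs that agree in their first $n$ symbols. Our example stores the binary digits of a density in a Toeplitz pattern. The distance to the resulting subshift is then penalized, as in the construction of Chazottes and Hochman \cite{CH}.

\begin{theorem}\label{thm:example}
Let $0<\gamma<1$ and $v_n=e^{-n^\gamma}$. Let $X$ be the one-sided full shift over the alphabet $\{0,1\}^3$, and let $\Phi(x)$ be the first coordinate of the symbol $x_0$. There is $\varphi:X\to\bR$ with $\var_n\varphi=O(v_n)$ such that the function \eqref{eq:P} equals $t^2/2$ on $[0,1]$.
\end{theorem}
\begin{proof}
Fix $\gamma<\gamma'<1$ and put $k_l=\lceil2^{\gamma'l}\rceil$. Choose $l_0$ with $\sum_{l\ge l_0}2k_l2^{-l}\le1$. By induction on $l\ge l_0$ we reserve $2k_l$ residue classes modulo $2^l$, disjoint from all classes reserved before.

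For $s\in[0,1)$ let $u_i$ be the fractional part of $is$. We define a point $x(s)\in X$ by its three coordinate sequences.
\begin{itemize}
\item The first is $a_i=u_i+s-u_{i+1}\in\{0,1\}$.
\item The second is the parity of the $2$-adic valuation of $i+1$.
\item For the third, consider a block $[j2^l,(j+1)2^l)$ with $l\ge l_0$. In the $2k_l$ positions of this block reserved at stage $l$ we write the first $k_l$ binary digits of $s$ and of $u_{j2^l}$. Positions that are never reserved carry the digit $0$.
\end{itemize}

Suppose that $\sigma^ix(s)$ and $\sigma^{i'}x(s')$ agree in their first $2^{l+1}$ symbols, where $l\ge l_0$. We claim that $i\equiv i'$ modulo $2^l$. Otherwise $i-i'$ has valuation $j<l$. Choose $0\le e<2^{j+2}$ such that $i+1+e$ has valuation $j+1$. Then $i'+1+e$ has valuation $j$, so the second coordinates differ at position $e$. This proves the claim.

Hence both windows contain a complete block of length $2^l$ at the same offset $e<2^l$. Reading the third coordinate gives
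\[
|s-s'|\le2^{-k_l}\quad\text{and}\quad|u_{i+e}-u'_{i'+e}|\le2^{-k_l},
\]
where $u'$ is the sequence associated with $s'$. Since $u_i=u_{i+e}-es+\sum_{j=i}^{i+e-1}a_j$, we obtain $|u_i-u'_{i'}|\le2^{l-k_l}$.

Let $Y$ be the closure of the set of all points $\sigma^ix(s)$. By these estimates, assigning to $\sigma^ix(s)$ the numbers $s$ and $u_i$ defines two continuous functions $s,u:Y\to[0,1]$ whose $n$-th variations are $O(v_n)$. On $Y$ they satisfy
\[
s\circ\sigma=s\quad\text{and}\quad\Phi=s+u-u\circ\sigma.
\]

For $x\in X$ let $n(x)\le\infty$ be the length of the longest prefix that $x$ shares with a point of $Y$. Choose such a point $\pi(x)\in Y$, depending only on this prefix. If $x$ and $y$ agree in their first $n$ symbols, then so do $\pi(x)$ and $\pi(y)$. We extend $s$ and $u$ to $X$ by composing with $\pi$, which preserves the bounds on their variations.

Put $w(x)=v_{n(x)}$, where $v_\infty=0$. Then $\var_nw\le v_n$. The function $G=\Phi-s-u+u\circ\sigma$ vanishes on $Y$, and $\var_nG\le C_1v_n$ for some constant $C_1$. Therefore $|G|\le C_1w$. We define
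\[
\varphi=-s^2/2-C_1w.
\]
For $t\in[0,1]$ and every invariant measure $\mu$,
\[
\int(\varphi+t\Phi)\,d\mu=\int\big(ts-s^2/2+tG-C_1w\big)\,d\mu\le t^2/2.
\]
Equality holds for every invariant measure on the non-empty compact invariant set $\{y\in Y:s(y)=t\}$.
\end{proof}

\end{document}
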